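\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\mom}[1]{\left\|#1\right\|_{3/2}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{\textbf{Near-linear time diagonalization of non-Hermitian structured matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
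\maketitle

\begin{abstract}
The eigenvalues of an $n\times n$ Hermitian tridiagonal matrix can be approximated in near-linear time. Without symmetry, the known bounds on the number of bit operations are at least quadratic, even for tridiagonal and for Toeplitz matrices.

We show that symmetry is not needed. Given a structured matrix $A$ with $b$-bit parameters and a tolerance $\delta$, our randomized algorithm finds a diagonal $\Lambda$ and an implicitly represented $V$ with $\norm{A-V\Lambda V^{-1}}\le\delta$. It applies to two classes:
\begin{enumerate}
\item Matrices whose off-diagonal blocks have rank at most $t$, in $n\,(t+b+\log(n/\delta))^{O(1)}$ bit operations. These include all band matrices and all quasiseparable matrices.
\item Matrices of displacement rank $r$ of Toeplitz-plus-Hankel type, in $n\,(r+b+\log(n/\delta))^{O(1)}$ bit operations. These include all Toeplitz and all Hankel matrices.
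\end{enumerate}
Vectors can be multiplied by $V$ and $V^{-1}$ within the same bounds. Nothing is assumed about eigenvalue gaps, normality or diagonalizability.

The algorithm follows the recursion by which De Sa, Gu, Puttagunta, R\'e and Rudra compute quasiseparable resolvents in exact arithmetic. The main new ingredient is a random perturbation that preserves rank structure and makes every eigenproblem in this recursion well conditioned. As an application, if $A$ is structured and power bounded, then $A^kv$ can be approximated in time near-linear in $n$ and polylogarithmic in $k$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

To diagonalize $A\in\C^{n\times n}$ with \emph{backward error} $\delta$ is to find a diagonal $\Lambda$ and an invertible $V$ such that
\begin{equation}
\label{eq:goal}
\norm{A-V\Lambda V^{-1}}\le\delta .
\end{equation}
The entries of $\Lambda$ are then the exact eigenvalues of a single matrix close to $A$. This is the usual specification of the non-Hermitian eigenproblem, since $A$ itself may be defective. Banks, Garza-Vargas, Kulkarni and Srivastava~\cite{BGKS} solved it for general matrices in $\tO(n^\omega)$ bit operations, where $\omega$ is the exponent of matrix multiplication.

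A structured matrix has about $n$ parameters and $n$ eigenvalues. If $V$ is stored implicitly, the size of the problem does not force even quadratic time. For Hermitian matrices, near-linear methods have been known for thirty years~\cite{GE95,VXCB16,OX22}. They rely on interlacing of eigenvalues and on orthogonality of eigenvectors, and both fail in general. The following problem has remained open.
\begin{quote}
\emph{Can every tridiagonal matrix, every Toeplitz matrix, and more generally every matrix with rank or displacement structure, be diagonalized with backward error $\delta$ in $n\cdot\mathrm{polylog}(n/\delta)$ bit operations?}
\end{quote}
We answer it affirmatively. To our knowledge, no subquadratic bound was known for either of the first two classes, even for the eigenvalues alone. Table~\ref{tab:res} compares the results.

\begin{table}[ht]
\centering
\small
\begin{tabular}{|l|l|l|}
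\hline
Class (no symmetry) & Earlier bounds & This paper\\
\hline
Tridiagonal & $\tO(n^2)$ bit operations, eigenvalues only, via~\cite{Pan02} & $\tO(n)$\\
\hline
Off-diagonal rank $t$ & $\tO(n^\omega)$ bit operations~\cite{BGKS} & $\tO(nt^{O(1)})$\\
 & about $tn^2$ flops, no worst-case guarantee~\cite{YXCCB17} & \\
\hline
Toeplitz, Hankel & $\tO(n^\omega)$ bit operations~\cite{BGKS} & $\tO(n)$\\
 & $\tO(n^2)$ arithmetic operations, generic inputs~\cite{PC99} & \\
\hline
\end{tabular}
\caption{Cost of the eigenproblem. The last column counts bit operations. Here $\tO$ hides factors polynomial in $\log(n/\delta)$ and in the bit length of the input numbers.}
\label{tab:res}
\end{table}

\paragraph{Rank structure.}
Split the index set into halves recursively. A matrix has \emph{hierarchical rank} $t$ if the two off-diagonal blocks created by each split have rank at most $t$ (Definition~\ref{defn:hier}). Every $t$-quasiseparable matrix~\cite{EG99} has this property. Examples are matrices of bandwidth $t$, their inverses, block companion matrices with blocks of order $t$, and diagonal matrices plus a term of rank $t$.

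\begin{thm}
\label{thm:main}
Let $A\in\C^{n\times n}$ have hierarchical rank $t$ and be given by $b$-bit generators. Let $0<\delta<1$ and $L=t+b+\log(n/\delta)$. A randomized algorithm uses $nL^{O(1)}$ bit operations and, with probability at least $1-1/n$, outputs a diagonal $\Lambda$ and a description of a matrix $V$ that satisfy~\eqref{eq:goal} and
\[
\log\left(\norm{V}\norm{V^{-1}}\right)=O\left(t\log^2n+b+\log(1/\delta)\right).
\]
From this description, each of $V$, $V^{-1}$, $V^T$ and $V^{-T}$ can be applied to a vector of norm at most $1$, with error at most $2^{-p}$, in $n(L+p)^{O(1)}$ bit operations.
\end{thm}

\paragraph{Displacement rank.}
Let $Y$ be the matrix with ones directly above and below the diagonal and zeros elsewhere. If $A$ is the sum of a Toeplitz and a Hankel matrix, then $YA-AY$ vanishes outside its first and last rows and columns. It therefore has an explicit factorization of rank $4$. Matrices for which this commutator has small rank are called Toeplitz-plus-Hankel-like.

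\begin{thm}
\label{thm:disp}
Let $A\in\C^{n\times n}$ be given by its first column and by $G,H\in\C^{n\times r}$ with $YA-AY=GH^T$, all with $b$-bit entries. Then the conclusions of Theorem~\ref{thm:main} hold with $L=r+b+\log(n/\delta)$, except that the bound on $\log(\norm V\norm{V^{-1}})$ becomes $L^{O(1)}$.
\end{thm}

\paragraph{The connection to structured resolvents.}
Our starting point is the work of De Sa, Gu, Puttagunta, R\'e and Rudra~\cite{DGPRR} on exact structured matrix-vector multiplication. They reduce multiplication to the computation of resolvent forms $w^T(z-A)^{-1}u$. For quasiseparable $A$ they compute such forms by recursing on the two diagonal blocks and restoring the off-diagonal blocks with the Woodbury identity~\cite[Section~6.1]{DGPRR}. This uses no symmetry and takes near-linearly many field operations.

The poles of the resolvent are the eigenvalues, so it is natural to use this recursion for the eigenproblem. As it stands, however, it produces polynomials of degree $n$ whose coefficients have about $nb$ bits. Any method that forms the exact characteristic polynomial has the same quadratic cost. We keep the recursion and store each resolvent by its poles and residues, to polylogarithmic precision. Most of the work goes into showing that this precision is enough.

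\paragraph{Some applications.}
If $A$ has a basis of eigenvectors with condition number $\kappa$, we obtain its own eigenvalues to within $\eps$ at a cost polynomial in $\log(\kappa/\eps)$. We can also advance a stable linear dynamical system by $k$ steps at a cost polynomial in $\log k$. For example, the distribution after $k$ steps of any Markov chain with a band transition matrix of constant width, reversible or not, can be approximated in $n\cdot\mathrm{polylog}(nk/\eps)$ time.

\paragraph{Limitations and paper organization.}
We have not optimized the exponents hidden in $L^{O(1)}$, and we make no claim about practical speed. For constant $t$ our bound on the condition number of $V$ is quasi-polynomial in $n$, whereas the dense algorithm of~\cite{BGKS} achieves a polynomial.

Section~\ref{sec:overview} outlines the method. Section~\ref{sec:problem} defines the perturbation and proves that it works. Section~\ref{sec:core} solves the eigenproblem for a diagonal matrix plus a rank-one term. Sections~\ref{sec:general} and~\ref{sec:disp} prove Theorems~\ref{thm:main} and~\ref{thm:disp}, and Section~\ref{sec:other} gives the applications. Appendix~\ref{sec:related} credits the earlier ideas that we use and states the standard facts that we assume.

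\section{Technical Overview}
\label{sec:overview}

A matrix of hierarchical rank $t$ is built from $1\times1$ matrices by direct sums and rank-one updates. Suppose that $M=V\Lambda V^{-1}$ is known and that we add $uw^T$. With $x=V^{-1}u$ and $y=V^Tw$, the new eigenvalues are governed by the zeros of
\[
f(z)=1-w^T(z-M)^{-1}u=1-\sum_i\frac{x_iy_i}{z-\lambda_i}.
\]
The new eigenvector matrix is $V$ times a Cauchy-like matrix. For Hermitian matrices this is the classical divide-and-conquer method~\cite{Cuppen81,GE95}. In general there are two obstacles.

\paragraph{Conditioning.}
The matrices met along the way can be defective or exponentially ill conditioned. A dense random perturbation would repair this~\cite{BGKS}, but it destroys the structure. A perturbation inside the band does not repair it (Proposition~\ref{prop:band}). Perturbing each subproblem in its current eigenbasis is also problematic. Such a perturbation must be smaller than the reciprocal of the current condition number, so the natural estimate multiplies the precision by a constant at each step. The result is polynomial precision instead of polylogarithmic.

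We instead pair each rank-one update with a small random rank-one update, taken in the original basis. The analysis follows the singular values of $z-M$ at a fixed point $z$. The given update can create only one new small singular value, and the random update removes one. We show that each pair multiplies a suitable fractional moment of the resolvent by only $O(n^2)$. There are $O(t\log n)$ pairs on a path from a leaf to the root, so the total loss is $2^{O(t\log^2n)}$. Integrating over $z$ turns this into bounds on all eigenvalue gaps and spectral projectors.

\paragraph{Locating the zeros.}
Without interlacing, we have no brackets for the zeros of $f$. We cover the plane by near-linearly many squares, each of which is close to at most one pole. On each square, $f$ with that pole cleared is approximated by a polynomial of polylogarithmic degree. By the Woodbury identity, $1/f$ is a resolvent form of the \emph{updated} matrix. The conditioning of that matrix therefore bounds $|f|$ from below away from the zeros. Rouch\'e's theorem then shows that the local polynomials have the correct zeros.

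\section{Problem Definition}
\label{sec:problem}

\subsection{Notation}

We write $\norm\cdot$ for the Euclidean and operator norms, $z-M$ for $zI-M$, and $\oplus$ for the direct sum. Transposes involve no conjugation. The singular values of an $m\times m$ matrix $X$ are listed in \emph{increasing} order, $\tau_1(X)\le\dots\le\tau_m(X)$. For a random variable $\xi$ we put $\mom\xi=(\Ex|\xi|^{3/2})^{2/3}$.

A \emph{$b$-bit number} is a complex number whose real and imaginary parts are integer multiples of $2^{-b}$ of absolute value at most $2^b$. Costs are bit operations on a random access machine. Throughout, $n\ge2$ and $t\ge1$.

\begin{defn}
A matrix is \emph{$K$-separated} if its eigenvalues are simple and at distance at least $1/K$ from one another, and each of its spectral projectors has norm at most $K$.
\end{defn}

If $M$ is $K$-separated and has order $m$, then its spectral decomposition gives
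\begin{equation}
\label{eq:resolvent}
\norm{(z-M)^{-1}}\le\frac{mK}{\dist(z,\spec M)}.
\end{equation}

\begin{lmm}
\label{lmm:robust}
Let $M$ be $K$-separated of order $m$, where $K\ge8m$. If $\|\widehat M-M\|\le K^{-3}$, then $\widehat M$ is $K^2$-separated.
\end{lmm}
\begin{proof}
Draw a circle of radius $1/(4K)$ around each eigenvalue of $M$. On these circles the resolvent of $M$ has norm at most $4mK^2$. Since $4mK^2\cdot K^{-3}\le1/2$, every matrix on the segment from $M$ to $\widehat M$ has resolvent norm at most $8mK^2$ there. By continuity, each circle encloses exactly one eigenvalue of $\widehat M$. These eigenvalues are at least $1/(2K)$ apart. Integrating the resolvent over a circle bounds the corresponding projector by $2mK\le K^2$.
\end{proof}

\subsection{Our Problem}
\label{subsec:problem}

Consider the binary tree whose root is the interval $\{1,\dots,n\}$ and in which each interval of length at least $2$ is split as evenly as possible. Its depth is $d=\lceil\log_2n\rceil$. For a node $\nu$, let $A_\nu$ be the principal submatrix of $A$ indexed by $\nu$.

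\begin{defn}
\label{defn:hier}
The matrix $A$ has \emph{hierarchical rank} $t$ if, for every node $\nu$ with children $\nu'$ and $\nu''$, both blocks $A[\nu',\nu'']$ and $A[\nu'',\nu']$ are sums of $t$ outer products. After padding the vectors with zeros, this gives
\begin{equation}
\label{eq:split}
A_\nu=A_{\nu'}\oplus A_{\nu''}+\sum_{i=1}^{2t}u_{\nu,i}w_{\nu,i}^T .
\end{equation}
The \emph{generators} of $A$ are its diagonal entries and the vectors $u_{\nu,i}$ and $w_{\nu,i}$.
\end{defn}

We divide $A$ and $\delta$ by a power of two of size $(2^btn)^{O(1)}$. This adds $O(b+\log(tn))$ to $\log(1/\delta)$, and it lets us assume until the end of Section~\ref{sec:general} that
\[
\norm{u_{\nu,i}},\norm{w_{\nu,i}}\le1,\qquad \max_j|A[j,j]|+\sum_{\nu,i}\norm{u_{\nu,i}}\norm{w_{\nu,i}}\le1 .
\]
Let $\gamma$ be the largest power of two that is at most $\delta/(6tn^2)$. A \emph{random term} of order $m$ is a matrix
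\[
E=\gamma\,\zeta\,gh^T,\qquad \zeta\in\C,\quad g,h\in\C^m,
\]
where $\zeta$ and the entries of $g$ and $h$ are independent and uniform on the square $\{|\mathrm{Re}\,z|,|\mathrm{Im}\,z|\le1/2\}$. We have $\norm E\le\gamma m$, and $-E$ has the same distribution as $E$. The algorithm will read only finitely many bits of these numbers, and it draws them when they are needed.

\begin{defn}
\label{defn:chain}
Define matrices $\widetilde A_\nu$ as follows, using independent random terms. At a leaf, $\widetilde A_\nu=A_\nu+E_\nu$. At a node $\nu$ with children $\nu'$ and $\nu''$, put
\[
M_0=\widetilde A_{\nu'}\oplus\widetilde A_{\nu''},\qquad
M_{2i-1}=M_{2i-2}+E_{\nu,i},\qquad
M_{2i}=M_{2i-1}+u_{\nu,i}w_{\nu,i}^T\qquad(1\le i\le2t),
\]
and $\widetilde A_\nu=M_{4t}$. The matrices at the leaves, and the matrices $M_0,\dots,M_{4t}$ at all other nodes, are the \emph{intermediate matrices}.
\end{defn}

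There are at most $3tn$ random terms and at most $6tn$ intermediate matrices. By the choice of $\gamma$, every intermediate matrix has norm at most $2$, and the matrix $\widetilde A$ at the root satisfies
\begin{equation}
\label{eq:close}
\|\widetilde A-A\|\le\delta/2 .
\end{equation}

\subsection{The Separation Lemma}

Set
\[
a=3\,(1458\,n^2)^{2t},\qquad K_1=360\,tn^2a^{3d+3},
\]
and let $K$ be the least power of two that is at least $K_1^2/\gamma^4$. Then $\log K=O(t\log^2n+\log(1/\delta))$. We will use freely that $K\ge100\,tn^3$ and $K\ge2/\delta$.

\begin{lmm}[Separation Lemma]
\label{lmm:sep}
With probability at least $1-1/(2n)$, every intermediate matrix is $K$-separated.
\end{lmm}

The proof tracks the two smallest singular values. For an $m\times m$ matrix $X$ and $J\in\{1,2\}$, define
\[
\Psi_J(X)=\prod_{i\le\min(J,m)}\max\left(1,\frac{\gamma}{\tau_i(X)}\right)\in[1,\infty].
\]

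\begin{lmm}
\label{lmm:step}
Let $X$ and $X'$ be fixed $m\times m$ matrices with $\rank(X'-X)\le1$, and let $E$ be a random term. For $J\in\{1,2\}$,
\[
\mom{\Psi_J(X'+E)}\le1458\,m^2\,\Psi_J(X).
\]
\end{lmm}
\begin{proof}
We may assume that $X$ is invertible. For any $m\times m$ matrix $N$ and $0\le j\le m$, let $\Delta_j(N)=\prod_{i>j}\tau_i(N)$. This is the norm of the exterior power $\bigwedge^{m-j}N$. Put
\[
\Gamma_J(N)=\max_{0\le j\le\min(J,m)}\gamma^j\Delta_j(N)=\prod_{i\le J}\max(\tau_i(N),\gamma)\prod_{i>J}\tau_i(N).
\]
Here and below, products are restricted to $1\le i\le m$. The two expressions agree because the $\tau_i$ increase. For invertible $N$ we have $\Psi_J(N)=\Gamma_J(N)/|\det N|$. We bound this numerator and denominator separately for $N=X'+E$.

\emph{The numerator.} For vectors $v,h$ and $k\ge1$, multilinearity gives
\[
\textstyle\bigwedge^k(X'+vh^T)=\bigwedge^kX'+(v\wedge\cdot)\circ\bigwedge^{k-1}X'\circ\iota_h,
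\]
where $\iota_h$ is contraction with the functional $h^T$. The maps $v\wedge\cdot$ and $\iota_h$ have norms at most $\norm v$ and $\norm h$. Hence $\Delta_j(X'+E)\le\Delta_j(X')+\gamma m\,\Delta_{j+1}(X')$ for $j<m$, while $\Delta_m=1$ for every matrix. It follows that
\begin{equation}
\label{eq:num}
\Gamma_J(X'+E)\le(m+1)\,\Gamma_{J+1}(X').
\end{equation}

\emph{The denominator.} We first claim that for $\alpha,\beta\in\C$ not both zero,
\begin{equation}
\label{eq:scalar}
\Ex\,|\alpha+\beta\zeta|^{-3/2}\le27\,\max(|\alpha|,|\beta|)^{-3/2}.
\end{equation}
If $|\alpha|>2|\beta|$, this holds because $|\alpha+\beta\zeta|\ge|\alpha|/2$. Otherwise, note that among sets of area $1$ the integral of $|z|^{-3/2}$ is largest on the disc centered at $0$, where it equals $4\pi^{3/4}<9.5$. The expectation is then at most $9.5\,|\beta|^{-3/2}$, and~\eqref{eq:scalar} follows from $9.5\cdot2^{3/2}<27$.

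Now $\det(X'+E)=\det X'+\gamma\zeta\,h^T\adj(X')\,g$. The adjugate has norm $\Delta_1(X')$, so one of its entries, say in position $(i,j)$, has modulus at least $\Delta_1(X')/m$. This is positive because $\rank X'\ge m-1$. Applying~\eqref{eq:scalar} to the variable $h_i$ and then to $g_j$ gives
\[
\Ex\,|h^T\adj(X')\,g|^{-3/2}\le27^2\,(\Delta_1(X')/m)^{-3/2}.
\]
Applying~\eqref{eq:scalar} to $\zeta$ with $g$ and $h$ fixed, and then averaging, gives
\[
\Ex\,|\det(X'+E)|^{-3/2}\le27\,\min\left(|\det X'|^{-3/2},\;27^2\,(\gamma\Delta_1(X')/m)^{-3/2}\right).
\]
Therefore
\begin{equation}
\label{eq:den}
\mom{1/\det(X'+E)}\le729\,m/\Gamma_1(X').
\end{equation}

\emph{The quotient.} Since $X'-X$ has rank at most $1$, we have $\tau_{i+1}(X')\ge\tau_i(X)$. Thus
\[
\frac{\Gamma_{J+1}(X')}{\Gamma_1(X')}=\prod_{2\le i\le J+1}\max\left(1,\frac\gamma{\tau_i(X')}\right)\le\Psi_J(X).
\]
Combining this with~\eqref{eq:num} and~\eqref{eq:den} proves the lemma.
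\end{proof}

It matters that the bound is \emph{linear} in $\Psi_J(X)$. A direct estimate from the Woodbury identity would involve the square of the old resolvent norm.

\begin{lmm}
\label{lmm:moments}
For every intermediate matrix $M$ and every fixed $z\in\C$, we have $\mom{\Psi_2(z-M)}\le a^{2d+2}$.
\end{lmm}
\begin{proof}
We show by induction that the intermediate matrices at a node of height $j$ satisfy
\[
\mom{\Psi_1(z-M)}\le a^{j+1},\qquad\mom{\Psi_2(z-M)}\le a^{2j+2}.
\]
At a leaf, apply Lemma~\ref{lmm:step} with the $1\times1$ matrices $X=\gamma$ and $X'=z-A_\nu$.

Let $j\ge1$. The singular values of a direct sum are those of its summands, so
\begin{align*}
\Psi_1(X_1\oplus X_2)&\le\Psi_1(X_1)+\Psi_1(X_2),\\
\Psi_2(X_1\oplus X_2)&\le\Psi_2(X_1)+\Psi_2(X_2)+\Psi_1(X_1)\Psi_1(X_2).
\end{align*}
The matrices at the two children are independent. Hence the two moments for $M_0$ are at most $2a^j$ and $3a^{2j}$.

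Condition on $M_{2i-2}$ and put $X=z-M_{2i-2}$. Each of $z-M_{2i-1}$ and $z-M_{2i}$ has the form $X'-E_{\nu,i}$, where $X'$ is $X$ or $X-u_{\nu,i}w_{\nu,i}^T$. By Lemma~\ref{lmm:step}, their moments exceed those for $M_{2i-2}$ by a factor of at most $1458\,n^2$. Over the $2t$ values of $i$ the total factor is at most $a/3$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:sep}]
The disc $|z|\le3$ has area less than $30$. By Lemma~\ref{lmm:moments}, Fubini's theorem, Markov's inequality and a union bound, with probability at least $1-1/(2n)$ every intermediate matrix $M$ satisfies
\begin{equation}
\label{eq:area}
\int_{|z|\le3}\Psi_2(z-M)^{3/2}\,d^2z\le K_1 ,
\end{equation}
where $d^2z$ is area measure. Assume this, and let $\rho=\gamma^3/K_1<1$.

Suppose that two eigenvalues $\lambda,\lambda'$ of $M$, counted with multiplicity, satisfy $|\lambda-\lambda'|<\rho$. For $|z-\lambda|\le\rho$, Weyl's inequality gives
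\[
\tau_1(z-M)\,\tau_2(z-M)\le|z-\lambda|\,|z-\lambda'|\le2\rho^2 .
\]
This disc lies in $|z|\le3$. It contributes at least $\pi\rho^2(\gamma^2/2\rho^2)^{3/2}>\gamma^3/\rho=K_1$ to~\eqref{eq:area}, a contradiction. So the eigenvalues are simple and at least $\rho\ge1/K$ apart.

Let $P$ be the projector for an eigenvalue $\lambda$. For $0<s<\rho$ we have $2\pi\norm P\le\oint_{|z-\lambda|=s}\norm{(z-M)^{-1}}\,|dz|$. Integrate over $s$ and use $\norm{(z-M)^{-1}}\le\Psi_2(z-M)^{3/2}/\gamma$. This gives $2\pi\rho\norm P\le K_1/\gamma$, so $\norm P\le K$.
\end{proof}

\section{Core Eigenvalue Algorithm}
\label{sec:core}

This section is deterministic. We compute the eigenvalues of a diagonal matrix plus a rank-one term, assuming that the sum is separated.

\subsection{Evaluating Cauchy sums}

We need a simple form of the multipole method~\cite{GR87}. We include the argument because the number of bits matters.

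\begin{lmm}
\label{lmm:cauchy}
Let $m\le2^p$. Let the numbers $c_i,\lambda_i$ $(i\le m)$ and $z_j$ $(j\le m')$ have modulus at most $2^p$, and suppose that $|z_j-\lambda_i|\ge2^{-p}$ for all $i,j$. Then all the sums $\sum_ic_i/(z_j-\lambda_i)$ can be computed to within $2^{-p}$ in $(m+m')p^{O(1)}$ bit operations. The inputs are needed only to $O(p)$ bits.
\end{lmm}
\begin{proof}
The partial derivatives of the sums are bounded by $2^{O(p)}$, which justifies rounding the inputs. Build a quadtree on a bounding square, down to side $2^{-p-4}$, and keep the squares that contain some $\lambda_i$. There are $O(p)$ levels. For a square $Q$ with center $z_Q$ and side $s$, store the moments $\sum_{\lambda_i\in Q}c_i((\lambda_i-z_Q)/s)^k$ for $0\le k<k_0$, where $k_0=O(p)$.

Call $Q$ \emph{far} from a target $z$ if $|z-z_Q|\ge2s$. Every stored square on the last level is far from $z$, and each level has only $O(1)$ squares that are not. Descending from the root therefore finds $O(p)$ far squares that partition the $\lambda_i$. For $\lambda_i$ in a far square,
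\[
\frac1{z-\lambda_i}=\frac1{z-z_Q}\sum_{k\ge0}\left(\frac{\lambda_i-z_Q}{s}\right)^k\left(\frac{s}{z-z_Q}\right)^k ,
\]
and the ratio of this series is at most $1/2$ in modulus. So $k_0=O(p)$ terms suffice. Both bases in parentheses have modulus at most $1$, and all other quantities are bounded by $2^{O(p)}$. Fixed-point arithmetic with $O(p)$ bits is therefore accurate enough.
\end{proof}

\subsection{Solving the secular equation}

\begin{lmm}
\label{lmm:secular}
Let $m\le2^p$. Let $\Lambda=\diag(\lambda_1,\dots,\lambda_m)$ and $x,y\in\C^m$ have $O(p)$-bit entries and norms at most $2^p$. Suppose that both $\Lambda$ and $B=\Lambda+xy^T$ are $2^p$-separated. Then the eigenvalues of $B$ can be computed to within $2^{-p}$ in $mp^{O(1)}$ bit operations.
\end{lmm}

The hypotheses remain true when $p$ is increased, so the lemma gives any higher accuracy as well.

\begin{proof}
The determinant lemma and the rank-one Woodbury identity give
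\begin{equation}
\label{eq:secular}
f(z):=1-\sum_i\frac{x_iy_i}{z-\lambda_i}=\frac{\det(z-B)}{\det(z-\Lambda)},\qquad\frac1{f(z)}=1+y^T(z-B)^{-1}x .
\end{equation}
Let $\sigma=2^{-p-10}$. Call $z$ \emph{clear} if it is at distance at least $\sigma$ from the spectra of both $\Lambda$ and $B$. By~\eqref{eq:resolvent} and~\eqref{eq:secular},
\begin{equation}
\label{eq:lower}
|f(z)|\ge2^{-4p-1}\sigma\qquad\text{at every clear point }z.
\end{equation}

\emph{Step 1: subdivision.} The square of side $2^{2p+2}$ centered at $0$ contains both spectra. Starting from it, split a square with center $c$ and side $s$ into four whenever the disc $|z-c|\le8s$ contains at least two of the $\lambda_i$. A square that is split has $16s\ge2^{-p}$. Hence there are $O(p)$ levels, and every final square has side $s\ge2^{-p-5}=32\sigma$.

On each level, a given $\lambda_i$ lies in $O(1)$ of the discs. So there are $O(mp)$ final squares. The disc of a child lies in that of its parent, so we can find them all in $mp^{O(1)}$ time by passing lists of points down the tree.

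\emph{Step 2: local polynomials.} Fix a final square with center $c$ and side $s$. If the disc $|z-c|\le8s$ contains a point $\lambda_i$, put $\varphi(z)=(z-\lambda_i)f(z)$. Otherwise put $\varphi=f$. By~\eqref{eq:secular}, $\varphi$ is holomorphic on this disc, and its zeros there are exactly the eigenvalues of $B$. On $|z-c|\le6s$ all other poles are at distance at least $2s$, so $|\varphi|\le2^{O(p)}$ there. By~\eqref{eq:lower}, $|\varphi|\ge2^{-4p-1}\sigma^2$ at clear points.

Choose $\rho\in\{3s,5s\}$ so that the circle $|z-c|=\rho$ is at distance at least $s$ from every pole. Write $\varphi(c+\rho\xi)=\sum_k\varphi_k\xi^k$. Cauchy's estimate gives $|\varphi_k|\le2^{O(p)}(5/6)^k$. Interpolating at the $N$th roots of unity replaces each $\xi^k$ by $\xi^{k\bmod N}$. The error on $|\xi|\le1$ is thus at most $2\sum_{k\ge N}|\varphi_k|$. Errors of size $\eps$ in the sampled values add at most $N\eps$.

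With $N=O(p)$ samples of $O(p)$ bits each, we therefore obtain a polynomial $T$ such that
\begin{equation}
\label{eq:approx}
|T(z)-\varphi(z)|<2^{-4p-1}\sigma^2\qquad\text{for }|z-c|\le3s .
\end{equation}
As a polynomial in $\xi$, it has degree $O(p)$ and $O(p)$-bit coefficients. The $O(mp^2)$ samples for all squares come from one use of Lemma~\ref{lmm:cauchy}, with parameter $O(p)$.

\emph{Step 3: comparing zeros.} Let $|z_0-c|\le2s$. The disc of radius $6\sigma$ around $z_0$ contains at most one eigenvalue of $\Lambda$ and at most one of $B$. Each of these points is at distance less than $\sigma$ from at most one of the circles of radii $\sigma$, $3\sigma$, $5\sigma$ around $z_0$. So one of the three circles consists of clear points. By~\eqref{eq:approx} and Rouch\'e's theorem, $T$ and $\varphi$ have equally many zeros inside that circle.

In particular $T\ne0$. Taking $z_0$ to be a zero of $T$ or of $\varphi$ yields two conclusions. Every zero of $T$ within $2s$ of $c$ is within $5\sigma$ of an eigenvalue of $B$. Every eigenvalue of $B$ in the square is within $5\sigma$ of a zero of $T$.

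\emph{Step 4: collecting the eigenvalues.} For each final square, approximate all zeros of $T$ to within $\sigma$, in $p^{O(1)}$ time. Keep the approximations that lie within $3s/2$ of $c$. This gives $O(mp^2)$ points in total. By Step~3, each is within $6\sigma$ of an eigenvalue of $B$, and each eigenvalue is within $6\sigma$ of one of them. Points that belong to the same eigenvalue are at most $12\sigma$ apart, and other pairs are more than $1000\sigma$ apart. Sorting the points into grid cells of side $16\sigma$ and comparing adjacent cells leaves one point for each eigenvalue.
\end{proof}

\section{The General Algorithm}
\label{sec:general}

Let $\eta=K^{-10}$. We say that $(V,\Lambda)$ \emph{represents $M$ with error $e$} if $\Lambda$ is diagonal with $O(\log K)$-bit entries and
\[
\norm V\le K^3,\qquad\norm{V^{-1}}\le K^3,\qquad\norm{V\Lambda V^{-1}-M}\le e .
\]
Algorithm~\ref{algo:main} computes such a pair for every intermediate matrix.

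The matrix $V$ is never written out. It is a product of factors, each specified by finitely many bits. A factor is \emph{defined} in terms of the exact eigenvalues $\mu_j$ of a stored matrix $\Lambda+xy^T$. When we need to apply it, we approximate the $\mu_j$ as accurately as necessary. Thus $V$ is an exactly defined matrix, and rounding errors in applying it do not change it.

\begin{algorithm}[ht]
\caption{\textsc{Diagonalize}}
\label{algo:main}
\begin{algorithmic}[1]
\Function{Update}{$V,\Lambda,u,w$}\Comment{Adds $uw^T$ to a matrix of order $m$}
\State Compute $x\approx V^{-1}u$ and $y\approx V^Tw$, each entry to within $\eta$ and with $O(\log K)$ bits
\State Replace every entry of $x$ or $y$ of modulus less than $\eta$ by $\eta$\label{step:nudge}
\State Compute $\Lambda'\approx\diag(\mu_j)$ to within $\eta$, where $\mu_j$ are the eigenvalues of $B=\Lambda+xy^T$\label{step:eig}
\State Let $C$ denote the matrix with entries $C[i,j]=x_i/(\mu_j-\lambda_i)$
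\State Draw $q$ uniformly from $\{0,1/K,\dots,(K-1)/K\}^m$
\State Find a diagonal matrix $S$ of powers of two with $1/4\le|(q^TVCS)_j|\le2$ for all $j$\label{step:scale}
\State \Return $(VCS,\Lambda')$\Comment{The factor $CS$ is stored as $(\Lambda,x,y,\Lambda',S)$}
\EndFunction
\Function{Diagonalize}{$\nu$}
\If{$\nu$ is a leaf} \Return $(1,\lambda)$, where $\lambda$ is $\widetilde A_\nu$ rounded to within $\eta$
\EndIf
\State $(V,\Lambda)\gets\Call{Diagonalize}{\nu'}\oplus\Call{Diagonalize}{\nu''}$
\For{$i=1,\dots,2t$}
\State $(V,\Lambda)\gets\Call{Update}{V,\Lambda,\gamma\zeta g,h}$, where $E_{\nu,i}=\gamma\zeta gh^T$
\State $(V,\Lambda)\gets\Call{Update}{V,\Lambda,u_{\nu,i},w_{\nu,i}}$
\EndFor
\State \Return $(V,\Lambda)$
\EndFunction
\end{algorithmic}
\end{algorithm}

\subsection{Error analysis}

The next lemma shows that errors add from one update to the next. They are not multiplied by a condition number.

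\begin{lmm}
\label{lmm:update}
Let $M$ and $M'=M+uw^T$ be $K$-separated matrices of order $m\le n$ and norm at most $2$, with $\norm u,\norm w\le K$. Suppose that $(V,\Lambda)$ represents $M$ with error $e\le K^{-3}-2K^{-4}$. Then the following hold.
\begin{enumerate}
\item[(i)] $\Lambda$ and $B$ are $K^8$-separated, $\norm x,\norm y\le K^5$, and $K^{-33}\le|\mu_j-\lambda_i|\le6$ for all $i,j$.
\item[(ii)] With probability at least $1-m/K$, every entry of $q^TVC$ has modulus between $K^{-O(1)}$ and $K^{O(1)}$, and the output of \textsc{Update} represents $M'$ with error $e+2K^{-4}$.
\end{enumerate}
\end{lmm}
\begin{proof}
After Step~\ref{step:nudge}, each entry of $x$ and $y$ has modulus at least $\eta$ and is within $3\eta$ of its intended value. Hence $\norm x,\norm y\le K^5$, and both $\norm{Vx-u}$ and $\norm{V^{-T}y-w}$ are at most $\eta K^4$. The matrix
\[
\widehat M=VBV^{-1}=V\Lambda V^{-1}+(Vx)(V^{-T}y)^T
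\]
therefore satisfies
\begin{equation}
\label{eq:hat}
\|\widehat M-M'\|\le e+3\eta K^5\le e+K^{-4}.
\end{equation}
By Lemma~\ref{lmm:robust}, $V\Lambda V^{-1}$ and $\widehat M$ are $K^2$-separated. So the $\lambda_i$ are at least $K^{-2}$ apart, and $B$ is $K^8$-separated. All the $\lambda_i$ and $\mu_j$ have modulus at most $3$.

No $\lambda_i$ is an eigenvalue of $B$, because $\det(\lambda_i-B)=-x_iy_i\prod_{k\ne i}(\lambda_i-\lambda_k)\ne0$. Thus $f(\mu_j)=0$ for every $j$, with $f$ as in~\eqref{eq:secular}. If $|\mu_j-\lambda_i|\le K^{-2}/2$, isolating the $i$th term of this equation gives
\[
\frac{\eta^2}{|\mu_j-\lambda_i|}\le1+2K^2\norm x\norm y\le K^{13}.
\]
This proves (i).

Column $j$ of $C$ is $c_j=(\mu_j-\Lambda)^{-1}x$. Since $y^Tc_j=1-f(\mu_j)=1$, we have $Bc_j=\Lambda c_j+x=\mu_jc_j$. So the columns $v_j$ of $VC$ are eigenvectors of $\widehat M$. The entries of $C$ have modulus between $\eta/6$ and $K^{38}$, so $\norm{v_j}$ lies between $K^{-O(1)}$ and $K^{O(1)}$.

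The vector $q$ is independent of $v_j$. Fix all its entries except the one that multiplies the largest entry of $v_j$. The $K$ possible values of $q^Tv_j$ are then at least $\norm{v_j}/(K\sqrt m)$ apart. Hence, with probability at least $1-m/K$,
\[
\frac{\norm{v_j}}{2K\sqrt m}\le|q^Tv_j|\le\sqrt m\norm{v_j}\qquad\text{for all }j.
\]
In that case the columns of $V'=VCS$ have norms between $1/(4\sqrt m)$ and $4K\sqrt m$, so $\norm{V'}\le4Km\le K^3$.

The $j$th projector of $\widehat M$ is column $j$ of $V'$ times row $j$ of $V'^{-1}$, and its norm is the product of their norms. So each row of $V'^{-1}$ has norm at most $4\sqrt mK^2$, and $\norm{V'^{-1}}\le4mK^2\le K^3$. Finally, $\widehat M=V'\diag(\mu_j)V'^{-1}$. Replacing $\diag(\mu_j)$ by $\Lambda'$ changes this matrix by at most $\eta K^6=K^{-4}$. Together with~\eqref{eq:hat}, this proves (ii).
\end{proof}

\subsection{Runtime analysis}

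Call an update \emph{successful} if the hypotheses of Lemma~\ref{lmm:update} hold and the event in part (ii) occurs.

\begin{lmm}
\label{lmm:apply}
Let $V$ be a matrix of order $m$ produced by Algorithm~\ref{algo:main} through successful updates. Then each of $V$, $V^{-1}$, $V^T$ and $V^{-T}$ can be applied to a vector of norm at most $2^p$, with error at most $2^{-p}$, in $m(p+\log K)^{O(1)}$ bit operations.
\end{lmm}
\begin{proof}
First consider one factor $CS$. Define $\widetilde C[j,i]=y_i/(\mu_j-\lambda_i)$. As in the previous proof, row $j$ of $\widetilde C$ is a left eigenvector of $B$ for $\mu_j$. The $\mu_j$ are distinct, so $\Theta=\widetilde CC$ is diagonal and
\[
C^{-1}=\Theta^{-1}\widetilde C .
\]
The modulus of $\Theta[j,j]$ is the product of the norms of these left and right eigenvectors, divided by the norm of the $j$th projector of $B$. It is therefore at least $(\eta/6)^2K^{-8}$. It follows that $C$, $\widetilde C$, $\Theta^{\pm1}$ and $S^{\pm1}$ all have norm at most $K^{O(1)}$.

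By Lemma~\ref{lmm:update}(i) and Lemma~\ref{lmm:secular}, we can compute the $\mu_j$ to $O(p+\log K)$ bits. We put them in order by matching them to the stored $\Lambda'$. Up to diagonal scalings, multiplication by $C$, $\widetilde C$ or their transposes is a Cauchy sum, so Lemma~\ref{lmm:cauchy} applies. The diagonal of $\Theta$ is obtained by applying $\widetilde CC$ to the all-ones vector. This proves the claimed bound for one factor. Only the stored data of that factor were used.

The matrix $V$ is a product of at most $4td$ block diagonal matrices, whose blocks are such factors or identities. Each of these matrices, and its inverse, has norm at most $K^{O(1)}$. It suffices to apply each with $O(p+td\log K)$ correct bits. Since $td=O(\log K)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on the random terms, and assume the conclusion of Lemma~\ref{lmm:sep}. At a leaf the error is at most $\eta\le K^{-4}$. A direct sum preserves the bounds on $V$ and $V^{-1}$, and its error is the larger of the two errors. A successful update adds $2K^{-4}$. A path from a leaf to the root has at most $4td$ updates, so the error is always at most $(8td+1)K^{-4}\le K^{-3}-2K^{-4}$.

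Thus Lemma~\ref{lmm:update} applies to each update, provided that the earlier ones succeeded. There are at most $4tn$ updates, so all succeed except with probability $4tn^2/K\le1/(2n)$. Including Lemma~\ref{lmm:sep}, the total failure probability is at most $1/n$. At the root, \eqref{eq:close} gives
\[
\norm{A-V\Lambda V^{-1}}\le\delta/2+K^{-3}\le\delta,\qquad\norm V\norm{V^{-1}}\le K^6 .
\]

An update of order $m$ uses Lemma~\ref{lmm:apply} to compute $x$ and $y$, and Lemma~\ref{lmm:secular} in Step~\ref{step:eig}. For Step~\ref{step:scale} it computes $C^T(V^Tq)$ to within $K^{-O(1)}$. By Lemma~\ref{lmm:update}(ii), this determines every entry to small relative error, which is enough to choose $S$. So the update costs $m(\log K)^{O(1)}$.

Each node makes $4t$ updates, and the orders of all nodes sum to at most $n(d+1)$. The total cost is $n(\log K)^{O(1)}$, and we abort any run that exceeds this bound. In terms of the original $\delta$, before the rescaling in Section~\ref{subsec:problem}, we have $\log K=O(t\log^2n+b+\log(1/\delta))$. Lemma~\ref{lmm:apply} gives the last assertion.
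\end{proof}

\section{Displacement Rank}
\label{sec:disp}

Trigonometric transforms turn displacement structure into Cauchy-like structure~\cite{GKO95}, and the resulting off-diagonal blocks have small numerical rank~\cite{MRT05,CGSXZ07}. We give the form of this known reduction that we need. It must be a similarity, and it must recover the diagonal, which the commutator does not determine.

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
Let $F[j,k]=\sqrt{2/(n+1)}\,\sin(\pi jk/(n+1))$. This matrix is real, symmetric and orthogonal, and
\[
FYF=\diag(\theta_1,\dots,\theta_n),\qquad\theta_j=2\cos\frac{\pi j}{n+1}.
\]
The $\theta_j$ decrease, with gaps of at least $n^{-2}$. Put $A'=FAF$. Transforming the displacement equation gives
\begin{equation}
\label{eq:cauchylike}
A'[j,k]=\frac{\sum_{l=1}^r(FG)[j,l]\,(FH)[k,l]}{\theta_j-\theta_k}\qquad(j\ne k).
\end{equation}
Let $p$ be a sufficiently large constant multiple of $b+\log(nr/\delta)$. Compute $FG$, $FH$ and the $\theta_j$ to $p$ bits, and use the rounded values below. This changes each entry in~\eqref{eq:cauchylike} by at most $2^{-p}(2^bnr)^{O(1)}$.

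Consider a node with left child $\nu'$ and right child $\nu''$, and let $\theta_*=\max_{k\in\nu''}\theta_k$. Group the indices $j\in\nu'$ by the integer $i$ for which $2^i\le\theta_j-\theta_*<2^{i+1}$. There are $O(\log n)$ groups. For one group, let $c=\theta_*+3\cdot2^{i-1}$. Then $|c-\theta_j|\le2^{i-1}$, and $c-\theta_k\ge3\cdot2^{i-1}$ for $k\in\nu''$. Hence
\[
\frac1{\theta_j-\theta_k}=\sum_{s\ge0}\left(\frac{c-\theta_j}{2^i}\right)^s\cdot\frac1{c-\theta_k}\left(\frac{2^i}{c-\theta_k}\right)^s ,
\]
with ratio at most $1/3$ in modulus. Each term is a function of $j$ times a function of $k$, and both are $O(n^2)$ in modulus.

Truncate the series after $p$ terms and substitute it in~\eqref{eq:cauchylike}. This approximates $A'[\nu',\nu'']$ by $O(rp\log n)$ outer products, which we round to $O(p)$ bits. The block $A'[\nu'',\nu']$ is treated in the same way. We obtain generators that approximate the off-diagonal part $A'_{\rm off}$ of $A'$.

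For the diagonal, let $v=Fe_1$, where $e_1$ is the first unit vector. All entries of $v$ are at least $n^{-2}$, and $A'v=FAe_1$. Therefore
\[
A'[j,j]=\frac{(FAe_1)_j-(A'_{\rm off}\,v)_j}{v_j}.
\]
We evaluate this from the first column of $A$ and the generators just found.

All errors are at most $2^{-p}(2^bnr)^{O(1)}$. In $nL^{O(1)}$ time we have thus found a matrix $A''$ of hierarchical rank $O(rp\log n)$, with $O(p)$-bit generators, such that $\norm{A''-A'}\le\delta/2$. Apply Theorem~\ref{thm:main} to $A''$ with tolerance $\delta/2$, obtaining $(V,\Lambda)$. Since $F$ is orthogonal and can be applied in near-linear time, $(FV,\Lambda)$ has all the required properties.
\end{proof}

\section{Other Properties and Applications}
\label{sec:other}

In the two corollaries below, $A$ is given as in Theorem~\ref{thm:main} or~\ref{thm:disp}, and $t$ stands for the corresponding rank parameter. We take $0<\eps<1$, and a bound $\kappa\ge1$ is part of the input. The success probability is at least $1-1/n$.

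\subsection{Forward error}

\begin{cor}
Suppose that $A=WDW^{-1}$, with $D$ diagonal and $\norm W\norm{W^{-1}}\le\kappa$. Then all eigenvalues of $A$, with multiplicity, can be approximated to within $\eps$ in $n(t+b+\log(n\kappa/\eps))^{O(1)}$ bit operations.
\end{cor}
\begin{proof}
Take $\delta=\eps/(2n\kappa)$. By the Bauer--Fike theorem, every matrix on the segment from $A$ to $V\Lambda V^{-1}$ has its spectrum in the union of the discs of radius $\kappa\delta$ around the eigenvalues of $A$. By continuity, each component of this union contains equally many eigenvalues of the two endpoints. Each component has diameter at most $2n\kappa\delta=\eps$.
\end{proof}

\subsection{Powers and exponentials}

The next result does not require $A$ to be diagonalizable.

\begin{cor}
Let $k\ge1$ be an integer and let $\norm v\le1$. If $\norm{A^j}\le\kappa$ for $0\le j\le k$, then $A^kv$ can be computed to within $\eps$ in $n(t+b+\log(nk\kappa/\eps))^{O(1)}$ bit operations. The same holds for $e^{kA}v$ if $\norm{e^{sA}}\le\kappa$ for $0\le s\le k$.
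\end{cor}
\begin{proof}
Take $\delta=\eps/(4k\kappa^2)$ and $\widehat A=V\Lambda V^{-1}$. Expand $\widehat A^j$ by the number of factors $\widehat A-A$. For $j\le k$ this gives
\[
\|\widehat A^j-A^j\|\le\kappa\left((1+\kappa\delta)^j-1\right)\le\kappa\left(e^{k\kappa\delta}-1\right)\le\eps/2 .
\]
In particular $|\lambda_i|^j\le\kappa+1$ for $j\le k$. Repeated squaring therefore gives $\lambda_i^k$ to $p$ bits in $(p+\log(k\kappa))^{O(1)}$ time. We then evaluate $V\Lambda^kV^{-1}v$ to within $\eps/2$.

For the exponential, the Dyson series gives $\|e^{k\widehat A}-e^{kA}\|\le\kappa(e^{k\kappa\delta}-1)$. We evaluate $Ve^{k\Lambda}V^{-1}v$ in the same way.
\end{proof}

All powers of a stochastic matrix have norm at most $\sqrt n$. This gives the statement about Markov chains in Section~\ref{sec:intro}.

\subsection{The perturbation must leave the band}

The matrix $\widetilde A$ has small hierarchical rank, but it is not banded even when $A$ is. The following standard example shows that this cannot be avoided.

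\begin{prop}
\label{prop:band}
Let $Z$ have ones on the superdiagonal and zeros elsewhere. If $T=V\Lambda V^{-1}$ is tridiagonal and $\norm{T-Z}\le1/25$, then $\norm V\norm{V^{-1}}\ge2^{n-1}$.
\end{prop}
\begin{proof}
The characteristic polynomial of $T$ depends only on its diagonal and on the products of opposite off-diagonal entries. Replace each such pair by two copies of a square root of its product. This shows that $\norm\Lambda\le(1+2\sqrt{26})/25<0.48$. The $(1,n)$ entry of $T^{n-1}$ is the product of the superdiagonal entries, so it has modulus at least $0.96^{n-1}$. Now use $\norm{T^{n-1}}\le\norm V\norm{V^{-1}}\norm\Lambda^{n-1}$.
\end{proof}

\appendix
\section{Related Work and Known Results}
\label{sec:related}

The first relevant line of work concerns Hermitian matrices. The secular equation and the formula for the eigenvectors of a rank-one update appear in Bunch, Nielsen and Sorensen~\cite{BNS78}. Cuppen~\cite{Cuppen81} built a divide-and-conquer method on them, and Gu and Eisenstat~\cite{GE95} stabilized it and accelerated it with multipole expansions. Vogel et al.~\cite{VXCB16} and Ou and Xia~\cite{OX22} extended it to Hermitian matrices with rank structure, including Hermitian Toeplitz matrices. These are the algorithms closest to ours, and storing $V$ as a product of Cauchy-like factors comes from this line. The view of the recursion as a computation on resolvents, with no symmetry, is taken from~\cite{DGPRR}. That paper also asks for fast multiplication by a change-of-basis matrix, under the name Jordan efficiency, and obtains it in exact arithmetic for certain triangular band matrices.

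The second line concerns non-Hermitian structured matrices. Examples are the Ehrlich--Aberth method for tridiagonal matrices~\cite{BGT05}, structured QR for companion matrices~\cite{AMVW15}, and contour integration for matrices with rank structure~\cite{YXCCB17}. As published, each uses at least a quadratic number of flops to find all eigenvalues. Algebraic methods can be subquadratic in field operations, for instance for the characteristic polynomial of a generic Toeplitz matrix~\cite{KPSV21}, but they work with numbers of linear length. For polynomials, Moroz~\cite{Moroz21} finds well-conditioned roots in near-linear time from piecewise approximations of low degree. Lemma~\ref{lmm:secular} applies that idea to a rational function, with a subdivision adapted to its poles.

The third line is regularization by random perturbation, proposed by Davies~\cite{Davies07} and developed in~\cite{BKMS,BGKS}. From these papers we take the passage from singular values at a fixed point to eigenvalue condition numbers by integration, and the use of the two smallest singular values to bound gaps. Shah, Srivastava and Zeng~\cite{SSZ24} showed that a sparse random perturbation suffices, but its off-diagonal blocks have large rank. Fractional moments of resolvents and two-eigenvalue estimates come from the theory of random Schr\"odinger operators~\cite{AM93,Minami96}. Random low-rank terms have been used to remove a few small singular values in additive preconditioning~\cite{Pan10}. We believe that the perturbation of Definition~\ref{defn:chain} and its analysis in Lemmas~\ref{lmm:step} and~\ref{lmm:moments} are new.

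\subsection{Known Results}

We use the following facts without proof.
\begin{enumerate}
\item If $\lambda$ and $\lambda'$ are two eigenvalues of $X$, counted with multiplicity, then $\tau_1(X)\tau_2(X)\le|\lambda\lambda'|$. If $\rank(X'-X)\le1$, then $\tau_{i+1}(X')\ge\tau_i(X)$. Both are consequences of Weyl's inequalities~\cite[Section~3.3]{HJ}.
\item For every square $X$, $\det(X+uw^T)=\det X+w^T\adj(X)\,u$. If $X$ and $X-uw^T$ are invertible, then
\[
(X-uw^T)^{-1}=X^{-1}+\frac{X^{-1}uw^TX^{-1}}{1-w^TX^{-1}u}.
\]
\item (Bauer--Fike.) If $A=WDW^{-1}$ with $D$ diagonal, then every eigenvalue of $A+E$ is within $\norm W\norm{W^{-1}}\norm E$ of an eigenvalue of $A$.
\item All complex zeros of a nonzero polynomial of degree at most $p$ with $p$-bit coefficients can be approximated to within $2^{-p}$ in $p^{O(1)}$ bit operations~\cite{Pan02}.
\item The sine transform $F$ of Section~\ref{sec:disp} can be applied to a vector of $p$-bit numbers, with error at most $2^{-p}$, in $n(p+\log n)^{O(1)}$ bit operations, by the fast Fourier transform.
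\end{enumerate}

\end{document}
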